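\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathsf d}

\title{Minimax inference for diffusions from low frequency measurements,\\ up to the reflecting boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffusion with generator $\nabla\cdot(f\nabla)$, reflected at the boundary of a bounded smooth domain in $\R^d$, is observed at times $0,D,\dots,ND$, with $D>0$ fixed. We prove that the distance between the transition operators of two diffusivities is equivalent to an explicit norm of their difference. The domain need not be convex, no spectral hypothesis is made, and $f$ need not be known near the boundary. It follows that for $s$-regular $f$ the Gaussian process posteriors of Nickl (2024) contract in $L^2$ at the rate $N^{-s/(2s+2+d)}$, which we show to be minimax. The best rate previously known for $d\ge2$ was $N^{-(s-1)/(2s+2+d)}$. We also find the minimax $L^2$-rate on the whole domain when nothing is known about $f$ near the boundary. It is $N^{-s/(2s+4)}$ for $d=1$, $(N/\log N)^{-s/(2s+4)}$ for $d=2$, and $N^{-s/(2s+2+d)}$ for $d\ge3$.
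\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider a particle moving in an inhomogeneous medium that fills a bounded region $\cO\subset\R^d$ with impermeable walls. If the medium has diffusivity $f:\cO\to(0,\infty)$, the law of the particle evolves by the heat equation for $\mathcal L_f=\nabla\cdot(f\nabla)$ with Neumann boundary conditions, and its path solves
\begin{equation}\label{sde}
dX_t=\nabla f(X_t)\,dt+\sqrt{2f(X_t)}\,dW_t+\nu(X_t)\,dL_t,\qquad t\ge0.
\end{equation}
Here $W$ is a Brownian motion, $\nu$ the inward unit normal and $L$ the boundary local time. We start the process from its invariant law, which is uniform for every $f$, and write $\PP_f$ for its distribution. The data are $X^{(N)}=(X_0,X_D,\dots,X_{ND})$, and the lag $D>0$ stays fixed as $N\to\infty$. They depend on $f$ only through the transition operator $P_{D,f}=e^{D\mathcal L_f}$, so that estimating $f$ is a non-linear inverse problem.

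For $d=1$, Gobet, Hoffmann and Rei\ss{} \cite{GHR04} showed that an $H^s$-regular diffusivity can be estimated on compact subintervals at the optimal rate $N^{-s/(2s+3)}$; a Bayesian theory was given in \cite{NS17}. Consistency for $d\ge2$ is due to Nickl \cite{N24}. He assumed that $\cO$ is convex, that $f$ is known near $\partial\cO$ and that $s>\max(2+d/2,2d-1)$. He proved that Gaussian process posteriors then contract in $L^2$ at a logarithmic rate, and at the rate
\begin{equation}\label{old}
N^{-(s-1)/(2s+2+d)}
\end{equation}
under a condition on the first eigenfunction related to the hot spots conjecture. Alberti, Barnes, Jambhale and Nickl \cite{ABJN25} removed that condition, and obtained the rate (\ref{old}) in $L^1$. A proof of the conjecture for smooth simply connected planar domains has since been announced \cite{O26}; this widens the scope of \cite{N24} but does not change the rate. Algorithms for the model are developed in \cite{GW24}, and high frequency data are treated in \cite{HR22}. For a related deterministic problem with Dirichlet data see \cite{LL26}.

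To our knowledge (\ref{old}) is the best rate available for $d\ge2$. It does not reduce to the optimal one when $d=1$. We determine the optimal rates in all dimensions, with and without knowledge of $f$ near $\partial\cO$. Our first result sharpens the main theorems of \cite{N24} (Theorems 2 and 10 there) and the corresponding corollary in \cite{ABJN25}.

\begin{theorem}\label{intro1}
Let $\cO$ be a bounded smooth domain and $s>2+d/2$ an integer. Let $\Pi$ be the Gaussian process prior of \cite{N24}, and let $f_0\in H^s(\cO)$ satisfy $\inf f_0>1/4$ and $f_0=1/2$ wherever the cut-off function of that prior differs from one. Then for $M$ large enough
\[
\Pi\big(f:\|f-f_0\|_{L^2(\cO)}>MN^{-s/(2s+2+d)}\,\big|\,X^{(N)}\big)\to0
\]
in $\PP_{f_0}$-probability. The posterior mean converges at the same rate, and this rate is minimax optimal.
\end{theorem}

The full statement, Theorem \ref{bayes}, also covers priors that do not prescribe $f$ anywhere. In \cite{N24,ABJN25} the boundary hypothesis is explained by the fact that reflection dominates the dynamics near $\partial\cO$. Our second result measures the cost of this effect.

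\begin{theorem}\label{intro2}
Let $\cO$ and $s$ be as above, and assume nothing about $f$ near $\partial\cO$. The minimax rate for estimating $f$ in $L^2(\cO)$, over a ball in $H^s(\cO)$ of functions bounded away from zero, is
\begin{equation}\label{rN}
r_N=\begin{cases}N^{-s/(2s+4)},&d=1,\\ (N/\log N)^{-s/(2s+4)},&d=2,\\ N^{-s/(2s+2+d)},&d\ge3.\end{cases}
\end{equation}
\end{theorem}

See Theorem \ref{minimax} for the precise formulation. The boundary thus costs a power of $N$ on an interval, a logarithm in the plane, and nothing in higher dimensions. That estimation deteriorates at the end points of an interval was already observed in \cite[Sec.~3.3.8]{GHR04}.

Both theorems rest on a two-sided stability estimate, Theorem \ref{stab}. Its proof starts from the pseudo-linearisation identity of \cite{N24}, which relates $P_{D,f}-P_{D,g}$ to the functions $\nabla\cdot((f-g)\nabla e_j)$, where the $e_j$ are eigenfunctions of $\mathcal L_g$. From \cite{ABJN25} we take the idea of approximating a fixed function by finitely many $e_j$, used there to exclude common critical points in the interior. We approximate second derivatives as well, and do so up to the boundary. This lets us solve pointwise for $f-g$ and for its derivative along every vector field tangent to $\partial\cO$. Pointwise elimination between several solutions is familiar from hybrid imaging \cite{BU13}. Here it replaces the transport inequalities of \cite{N24,ABJN25}, and recovers the derivative that they lose.

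\section{Main results}

Throughout, $\cO\subset\R^d$, $d\ge1$, is a bounded connected open set with $C^\infty$ boundary, normalised to have volume one, and $s>2+d/2$ is an integer. For $0<f_{\min}<U$ we set
\[
\cF=\cF(U)=\{f\in H^s(\cO):f\ge f_{\min},\ \|f\|_{H^s}\le U\}.
\]
This set is bounded in $C^2(\bar\cO)$, so (\ref{sde}) is well posed \cite{LS84}. We write $P_{t,f}$ for the transition operators and $p_{t,f}$ for their kernels.

Function spaces are over $\cO$ unless stated otherwise, and $\langle u,v\rangle=\int_\cO uv$. The space $H^k_0$ is the closure of $C_c^\infty$ in $H^k$, and $H^{-k}=(H_0^k)^*$. For $k\ge2$ let $H^k_\nu=\{u\in H^k:\partial_\nu u=0\text{ on }\partial\cO\}$. We fix $\rho\in C^\infty(\bar\cO)$ which is positive in $\cO$ and equals $\mathrm{dist}(\cdot,\partial\cO)$ near $\partial\cO$. The Hilbert--Schmidt norm on $L^2$ is $\|\cdot\|_{HS}$. Constants in $\lesssim$ and $\simeq$ may depend on $\cO,s,f_{\min},U,D$, and on any time $t$, compact set or vector field fixed in the statement. They are uniform over $\cF$ and in $N$. Finally,
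\[
\delta_N=N^{-(s+1)/(2s+2+d)},\qquad \eta_N=\delta_N^{s/(s+1)}=N^{-s/(2s+2+d)}.
\]

\subsection{Two-sided stability of $f\mapsto P_{t,f}$}

For $h\in L^2$ define
\[
B_h(u,\psi)=\int_\cO h\,\nabla u\cdot\nabla\psi,\qquad \|h\|_*=\sup|B_h(u,\psi)|,
\]
the supremum being over $u\in H^{s+1}_\nu$ and $\psi\in H^2_\nu$ with $\|u\|_{H^{s+1}}\le1$ and $\|\psi\|_{H^2}\le1$. This quantity involves neither a diffusivity nor a time.

\begin{theorem}\label{stab}
For every $t>0$ and all $f,g\in\cF$,
\begin{gather}
\|P_{t,f}-P_{t,g}\|_{L^2\to L^2}\simeq\|P_{t,f}-P_{t,g}\|_{HS}\simeq\|f-g\|_*,\label{equiv}\\
\|f-g\|_{H^{-2}}+\|\rho(f-g)\|_{H^{-1}}\lesssim\|f-g\|_*\lesssim\|f-g\|_{(H^1)^*}.\label{sandwich}
\end{gather}
If $f=g$ outside a compact set $\cO_0\subset\cO$, then $\|f-g\|_*\simeq\|f-g\|_{(H^1)^*}$.
\end{theorem}

The last assertion shows that the forward bound of \cite[Theorem 11]{N24} can be reversed. By (\ref{equiv}) the backward map $P_{D,f}\mapsto P_{t,f}$, $t<D$, is Lipschitz on $\cF$; in \cite{N24} its modulus of continuity is logarithmic, or H\"older under the spectral condition. Estimates in $L^2$ follow.

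\begin{corollary}\label{cor}
Let $f,g\in\cF$ and $\omega=\|P_{D,f}-P_{D,g}\|_{L^2\to L^2}$. Then
\begin{equation}\label{holder}
\|\rho(f-g)\|_{L^2}\lesssim\omega^{s/(s+1)},\qquad\|f-g\|_{L^2}\lesssim\omega^{s/(s+2)},
\end{equation}
and neither exponent can be increased. Moreover $\|f-g\|_{L^2}\lesssim\|P_{D,f}-P_{D,g}\|_{H^2\to H^2}$.
\end{corollary}

The final inequality is that of \cite[Theorem 6]{N24} without its spectral and boundary hypotheses. It also strengthens the $L^1$-estimate of \cite[Theorem 2.2]{ABJN25}.

\subsection{Optimal recovery of $P_{t,f}$ and $f$}

\begin{theorem}\label{minimax}
Fix $t>0$ and a compact set $\cO_0\subset\cO$ with non-empty interior. Consider the following losses $\ell$ and rates $\varrho_N$:
\begin{itemize}
\item[A)] $\ell=\|\hat P-P_{t,f}\|$, in operator or Hilbert--Schmidt norm on $L^2$, and $\varrho_N=\delta_N$;
\item[B)] $\ell=\|\hat f-f\|_{L^2(\cO_0)}$ and $\varrho_N=\eta_N$;
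\item[C)] $\ell=\|\hat f-f\|_{L^2(\cO)}$ and $\varrho_N=r_N$ from (\ref{rN}).
\end{itemize}
In each case there is an estimator based on $X^{(N)}$ with $\sup_{f\in\cF}\EE_f\ell^2\lesssim\varrho_N^2$. Conversely, there is $c>0$ such that for all large $N$ every estimator satisfies
\[
\sup_{f\in\cF}\PP_f(\ell\ge c\varrho_N)\ge1/8.
\]
In A) and B) the lower bound persists if $f$ is known to equal a given constant $f_*\in(f_{\min},U)$ outside $\cO_0$.
\end{theorem}

For $t=D$ and convex $\cO$, the operator norm rate in A) was obtained in \cite[Theorem 3]{N24} when $s>2d-1$. Lower bounds in the $H^2\to H^2$ norm are given in \cite{N24,ABJN25}.

\begin{remark}[The role of the dimension]
The following calculation, which the proofs make rigorous, explains (\ref{rN}). Normal derivatives of Neumann eigenfunctions vanish at $\partial\cO$, while tangential ones need not. Take a perturbation $h$ that oscillates at scale $\varepsilon$ in the normal direction, lies at distance $m\varepsilon$ from $\partial\cO$, and has tangential frequency $k\in\mathbb Z^{d-1}$. Then $\|h\|_*$ is of order $\varepsilon^2(m+|k|)\|h\|_{L^2}$. The total variance at resolution $\varepsilon$ is therefore of order
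\[
\frac1{N\varepsilon^4}\sum_{1\le m\le1/\varepsilon}\ \sum_{|k|\le1/\varepsilon}\frac1{(m+|k|)^2}.
\]
The sum is bounded for $d=1$, logarithmic for $d=2$, and of order $\varepsilon^{2-d}$ for $d\ge3$.
\end{remark}

\subsection{Posterior contraction theorems}

We write $f_\theta=f_{\min}(1+e^\theta)$ and give $\theta$ a rescaled Gaussian series prior, as in \cite{MNP21,N24}. For $\xi_1,\dots,\xi_K\in H^s$, which may depend on $N$, let $\Pi=\Pi_N$ be the law of $f_\theta$, where
\begin{equation}\label{prior}
\theta=\theta_c=\sum_{k=1}^Kc_k\xi_k,\qquad c\sim\mathcal N\big(0,(N\delta_N^2)^{-1}I_K\big).
\end{equation}
The posterior is $d\Pi(f|X^{(N)})\propto\prod_{i=1}^Np_{D,f}(X_{(i-1)D},X_{iD})\,d\Pi(f)$.

\begin{condition}\label{cond}
The true diffusivity is $f_0=f_{\theta_0}$ with $\theta_0\in H^s$. There is a constant $C_0$ such that, for all $N$,
\begin{itemize}
\item[i)] $K\le C_0N\delta_N^2$, and $\|\theta_c\|_{H^s}\le C_0|c|$ for all $c\in\R^K$;
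\item[ii)] some $c^0\in\R^K$ satisfies $|c^0|\le C_0$ and $\|\theta_0-\theta_{c^0}\|_{(H^1)^*}\le C_0\delta_N$.
\end{itemize}
\end{condition}

\begin{proposition}\label{examples}
Condition \ref{cond} holds in the following cases.

A) Let $(\lambda_{k,1},e_{k,1})$ be the Neumann eigenpairs of $-\Delta$ and let $\zeta\in C_c^\infty(\cO)$. The $\xi$'s are $\zeta$ and $\lambda_{k,1}^{-s/2}\zeta e_{k,1}$, $1\le k<K\simeq N\delta_N^2$, and $\theta_0\in H^s$ satisfies $\zeta\theta_0=\theta_0$.

B) Let $(\tau_k)_{k\in\mathbb Z^d}$ be the real trigonometric basis of an open cube containing $\bar\cO$. The $\xi$'s are $(1+|k|^2)^{-s/2}\tau_k|_\cO$, $|k|\le N^{1/(2s+2+d)}$, and $\theta_0\in H^s$ is arbitrary.
\end{proposition}

Case A) with $f_{\min}=1/4$ is the prior used in \cite{N24,ABJN25}. Write $\bar f_N=E^\Pi[f|X^{(N)}]$ and $\bar\theta_N=E^\Pi[\theta|X^{(N)}]$.

\begin{theorem}\label{bayes}
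Assume Condition \ref{cond} and set $\mathcal A_N=\{f\in\cF(M):\|f-f_0\|_*\le M\delta_N\}$. If $M$ is large enough then, as $N\to\infty$,
\[
\Pi(\mathcal A_N|X^{(N)})\to1\ \text{ in }\PP_{f_0}\text{-probability},\qquad\PP_{f_0}(\bar f_N\in\mathcal A_N)\to1.
\]
For each $t>0$ we have, uniformly in $f\in\mathcal A_N$,
\begin{equation}\label{rates}
\|P_{t,f}-P_{t,f_0}\|_{HS}\lesssim\delta_N,\qquad\|\rho(f-f_0)\|_{L^2}\lesssim\eta_N,\qquad\|f-f_0\|_{L^2}\lesssim\delta_N^{s/(s+2)}.
\end{equation}
Suppose in addition that $\theta_0$ and all $\xi_k$ vanish outside a fixed compact subset of $\cO$. Then also $\PP_{f_0}(f_{\bar\theta_N}\in\mathcal A_N)\to1$, and the posterior, $\bar f_N$ and $f_{\bar\theta_N}$ all converge to $f_0$ at rate $\eta_N$ in $L^2(\cO)$.
\end{theorem}

Theorem \ref{intro1} follows from this theorem, Proposition \ref{examples}A) and Theorem \ref{minimax}B).

\begin{remark}[Unknown boundary values]
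The prior in Proposition \ref{examples}B) uses no information about $f_0$ near $\partial\cO$. Its posterior is minimax for every $P_{t,f}$, and for $f$ on compact subsets of $\cO$. Its rate on all of $\cO$ is still faster than (\ref{old}), because $s(s+1)/(s+2)>s-1$. We do not show that it attains $r_N$. That rate is achieved by a different estimator, constructed in Section \ref{onestep}. All our procedures use the value of $s$.
\end{remark}

\section{Proofs}

\subsection{Analytical background}

\subsubsection{Sobolev spaces and the generator}

Since $s-1>1+d/2$, we have $H^{s-1}\subset C^1$, $H^{s+1}\subset C^3$, and
\begin{equation}\label{mult}
\|ab\|_{H^k}\lesssim\|a\|_{H^{s-1}}\|b\|_{H^k},\qquad0\le k\le s-1.
\end{equation}
If $a$ is bounded in $H^{s-1}$ and $|a|$ is bounded below, then $1/a$ is bounded in $H^{s-1}$. The same facts hold on coordinate boxes. We use the usual interpolation inequalities, including \cite[Ch.~1, Sec.~12]{LM72}
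\begin{equation}\label{interp}
\|v\|_{L^2}\lesssim\|v\|_{H^{-k}}^{s/(s+k)}\|v\|_{H^s}^{k/(s+k)},\qquad k=1,2.
\end{equation}

For $f\in\cF$ the operator $A_f=-\mathcal L_f$ is non-negative and self-adjoint on the domain $H^2_\nu$, and $P_{t,f}=e^{-tA_f}$. If $(1+A_f)u=v$ then, for $0\le k\le s-1$,
\begin{equation}\label{ell}
\|u\|_{H^{k+2}}\lesssim\|v\|_{H^k},\qquad\|u\|_{W^{2,2d}}\lesssim\|v\|_{L^{2d}},\qquad\|u\|_{C^2}\lesssim\|v\|_{C^{0,1/2}}.
\end{equation}
The first bound follows by induction on $k$ from regularity for the Neumann Laplacian, (\ref{mult}) and $\Delta u=(u-v-\nabla f\cdot\nabla u)/f$. The others are the $L^p$ and Schauder estimates for the Neumann problem; see \cite[Ch.~2]{G85} and \cite[Sec.~6.7]{GT01}.

Let $(\lambda_{j,f},e_{j,f})_{j\ge0}$ be the eigenpairs of $A_f$, orthonormal and in increasing order, with $\lambda_{0,f}=0$ and $e_{0,f}=1$. The min-max principle, Weyl's law and (\ref{ell}) give
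\begin{equation}\label{weyl}
\lambda_{j,f}\simeq j^{2/d},\qquad\|e_{j,f}\|_{H^{s+1}}\lesssim(1+\lambda_{j,f})^{s+1}.
\end{equation}
Hence $P_{t,f}:L^2\to H^{s+1}_\nu$ is bounded, and $p_{t,f}(x,x')=\sum_je^{-t\lambda_{j,f}}e_{j,f}(x)e_{j,f}(x')$ is bounded in $C^1(\bar\cO\times\bar\cO)$, uniformly over $\cF$. The next two lemmas are proved in Section \ref{aux}.

\begin{lemma}\label{dense}
Let $u\in C^\infty(\bar\cO)$ satisfy $\partial_\nu u=0$, and let $\epsilon>0$. There is $\kappa\in\mathbb N$ such that for every $g\in\cF$ some $\tilde u\in\mathrm{span}(e_{0,g},\dots,e_{\kappa,g})$ satisfies $\|u-\tilde u\|_{C^2(\bar\cO)}\le\epsilon$.
\end{lemma}

\begin{lemma}\label{kernel}
We have $p_{D,f}(x,x')\simeq1$ for $f\in\cF$ and $x,x'\in\bar\cO$.
\end{lemma}

\subsubsection{Boundary coordinates}

In a collar of $\partial\cO$ we use normal coordinates $(z,y)$, where $z=\rho$ is the distance to $\partial\cO$ and $y$ is the nearest boundary point. In local coordinates $y=(y_1,\dots,y_{d-1})$,
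\begin{equation}\label{coords}
dx=\varpi\,dz\,dy,\qquad\nabla u\cdot\nabla\psi=\partial_zu\,\partial_z\psi+\sum_{a,b}G^{ab}\partial_{y_a}u\,\partial_{y_b}\psi,
\end{equation}
where $\varpi>0$ and the positive definite matrix $(G^{ab})$ are smooth. We split $B_h=B_h^{\rm n}+B_h^{\rm tan}$ accordingly whenever the integrand is supported in the collar. If $d=1$ there is no variable $y$, and $B_h^{\rm tan}=0$.

A \emph{boundary chart} is a box $Q=(0,z_0)\times(-\pi,\pi)^{d-1}$ in such coordinates, which are assumed smooth on a neighbourhood of $\bar Q$ in $\bar\cO$. Rescaling $y$ and reducing $z_0$ gives arbitrarily small charts around any boundary point. Every polynomial in $(z^2,y)$ extends from $Q$ to a smooth Neumann function on $\bar\cO$: multiply it by a cut-off that does not depend on $z$ near $z=0$. An \emph{interior chart} is an open cube with closure in $\cO$.

\subsection{The perturbation identity and the forward estimate}

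Fix $t>0$ and $f,g\in\cF$. Write $h=f-g$, $(\lambda_j,e_j)=(\lambda_{j,g},e_{j,g})$ and
\[
v_j=(P_{t,f}-P_{t,g})e_j\in H^{s+1}_\nu,\qquad q(\lambda,\mu)=\int_0^te^{-r\lambda-(t-r)\mu}dr=\frac{e^{-t\lambda}-e^{-t\mu}}{\mu-\lambda}.
\]
Green's formula gives $B_h(e_j,e_{k,f})=(\lambda_{k,f}-\lambda_j)\langle e_j,e_{k,f}\rangle$. Therefore
\begin{equation}\label{pseudo}
\langle v_j,e_{k,f}\rangle=-q(\lambda_j,\lambda_{k,f})\,B_h(e_j,e_{k,f}),
\end{equation}
which is the pseudo-linearisation identity of \cite{N24}. With $x=\mu-\lambda$ we have $1/q(\lambda,\mu)=e^{t\lambda}(x+x/(e^{tx}-1))$. Thus $1/q(\lambda,\mu)-e^{t\lambda}\mu$ is bounded on $\mu\ge0$, uniformly for bounded $\lambda$. The $e_{k,f}$ span a dense subspace of $H^1$, so (\ref{pseudo}) gives
\begin{equation}\label{inverted}
B_h(e_j,\psi)=-\langle e^{t\lambda_j}A_fv_j+\Gamma_jv_j,\psi\rangle,\qquad\psi\in H^1,
\end{equation}
where $\Gamma_j$ is a bounded function of $A_f$. For fixed $\kappa$, and all $j\le\kappa$ and $\psi\in H^2_\nu$, we obtain $\|\Gamma_j\|_{L^2\to L^2}\lesssim1$ and
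\begin{equation}\label{basic}
|B_h(e_j,\psi)|\lesssim\min\big(\|v_j\|_{L^2}\|\psi\|_{H^2},\ \|v_j\|_{H^2}\|\psi\|_{L^2}\big).
\end{equation}

\begin{lemma}\label{forward}
We have $\|P_{t,f}-P_{t,g}\|_{HS}\lesssim\|f-g\|_*$. Moreover $\|h\|_*\lesssim\|h\|_{(H^1)^*}$ for all $h\in L^2$.
\end{lemma}

\begin{proof}
The squared Hilbert--Schmidt norm is the sum of the squares of (\ref{pseudo}) over $j,k$. For $\lambda\le\mu$,
\[
q(\lambda,\mu)\le e^{-t\lambda}\min\big(t,(\mu-\lambda)^{-1}\big)\lesssim e^{-t\lambda}\frac{1+\lambda}{1+\mu}.
\]
By duality and (\ref{ell}),
\[
\sum_k\frac{B_h(e_j,e_{k,f})^2}{(1+\lambda_{k,f})^2}=\sup_{\|(1+A_f)\psi\|_{L^2}\le1}B_h(e_j,\psi)^2\lesssim\|h\|_*^2\|e_j\|_{H^{s+1}}^2.
\]
By (\ref{weyl}), the terms with $\lambda_j\le\lambda_{k,f}$ therefore contribute at most a multiple of $\|h\|_*^2\sum_je^{-2t\lambda_j}(1+\lambda_j)^{2s+4}\lesssim\|h\|_*^2$. For the remaining terms exchange $f$ and $g$. The second claim follows from $\|\nabla u\cdot\nabla\psi\|_{H^1}\lesssim\|u\|_{C^2}\|\psi\|_{H^2}$.
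\end{proof}

\subsection{Proofs of stability estimates}

\subsubsection{Jets of eigenfunctions}

A \emph{jet} on a chart $Q$ is a vector $Ju=(J_1u,\dots,J_nu)$. Each $J_i$ is either a differential operator of order at most two, with smooth coefficients on $\bar Q$ and no zero order term, or, in a boundary chart, the map $u\mapsto z^{-1}\partial_zu$. For $u\in H^{s+1}_\nu$ we have $z^{-1}\partial_zu(z,y)=\int_0^1(\partial_z^2u)(rz,y)\,dr$. By Minkowski's inequality and $\int_0^1r^{-1/2}dr<\infty$, it follows that
\begin{equation}\label{jetbd}
\|Ju\|_{L^\infty(Q)}\lesssim\|u\|_{C^2},\qquad\|Ju\|_{H^{s-1}(Q)}\lesssim\|u\|_{H^{s+1}},\qquad u\in H_\nu^{s+1}.
\end{equation}
We call $J$ \emph{free} if there are smooth Neumann functions $u_1,\dots,u_n$ for which the matrix $(Ju_1,\dots,Ju_n)$ is invertible at every point of $\bar Q$.

\begin{lemma}\label{frame}
Let $J$ be free. There is $\kappa$ such that for all $g\in\cF$ and $w\in H^{s-1}(Q)^n$ we can write
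\[
w=\sum_{j=1}^\kappa a_j\,Je_{j,g}\ \text{ on }Q,\qquad\|a_j\|_{H^{s-1}(Q)}\lesssim\|w\|_{H^{s-1}(Q)}.
\]
If $Q$ is a boundary chart, and $\partial_zw$ and all $\partial_zJe_{j,g}$ vanish at $z=0$, then so do the $\partial_za_j$.
\end{lemma}

\begin{proof}
By Lemma \ref{dense} and (\ref{jetbd}) there are $\tilde u_i=\sum_{j\le\kappa}\alpha_{ij}e_{j,g}$, close to $u_i$ in $C^2$, for which $\mathsf M=(J\tilde u_1,\dots,J\tilde u_n)$ satisfies $|\det\mathsf M|\gtrsim1$ on $Q$. We have $|\alpha_{ij}|\le\|\tilde u_i\|_{L^2}\lesssim1$, so $\mathsf M$ is bounded in $H^{s-1}(Q)$ by (\ref{weyl}) and (\ref{jetbd}). By Cramer's rule so is $\mathsf M^{-1}$. Put $a_j=\sum_i\alpha_{ij}(\mathsf M^{-1}w)_i$ and note that $Je_{0,g}=0$. The last claim follows from the chain rule, since $\mathsf M$ and $w$ are $C^1$.
\end{proof}

We need three free jets.
\begin{itemize}
\item[(J1)] In an interior chart, $Ju=(\nabla u,\Delta u)$. Take test functions equal to $x_1,\dots,x_d,|x|^2/2$ on $Q$. The matrix is triangular with determinant $d$.
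\item[(J2)] In a small boundary chart with $d\ge2$, $Ju=(z^{-1}\partial_zu,\partial_yu,\Delta u)$. Take $z^2/2,y_1,\dots,y_{d-1},|y|^2/2$. At the origin the matrix is triangular with determinant $\sum_aG^{aa}>0$, so it is invertible nearby. For $d=1$ we use only $Ju=z^{-1}\partial_zu$, with the function $z^2/2$.
\item[(J3)] In a boundary chart with $d\ge2$, $Ju=(\partial_y^\beta u)_{1\le|\beta|\le2}$. Take the monomials $y^\beta$. The matrix is triangular with diagonal entries $\beta!$. Here $\partial_zJu=0$ at $z=0$ for every $u\in H_\nu^{s+1}\subset C^3$.
\end{itemize}

By compactness we can cover $\cO$ by finitely many such charts, with a common $z_0$. We fix this cover and a subordinate partition of unity $\chi_Q\in C^\infty(\bar\cO)$. For boundary charts we take $\chi_Q$ supported in $\{z\le z_0/2\}$ and independent of $z$ near $z=0$. Multiplication by any $\chi_Q$ then preserves $H^2_\nu$. We also fix one $\kappa$ for which Lemma \ref{frame} holds for all these jets.

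\subsubsection{A representation of test functions}

We call a smooth vector field $V$ on $\bar\cO$ \emph{tangent} if $V\cdot\nu=0$ on $\partial\cO$.

\begin{proposition}\label{rep}
Let $V$ be tangent, $g\in\cF$ and $e_j=e_{j,g}$. There are linear maps $S_j,S_j^V:H_0^2\to H^2_\nu$, $1\le j\le\kappa$, with $S_j$ independent of $V$, such that for all $\psi\in H_0^2$
\begin{equation}\label{repeq}
\psi=\sum_j\nabla e_j\cdot\nabla S_j\psi,\qquad\nabla\cdot(\psi V)=\sum_j\nabla e_j\cdot\nabla S_j^V\psi,
\end{equation}
and $\|S_j\psi\|_{H^k}+\|S_j^V\psi\|_{H^k}\lesssim\|\psi\|_{H^k}$ for $k=0$ and $k=2$.
\end{proposition}

\begin{proof}
In a boundary chart the one-form dual to $V$ is $V_z\,dz+\sum_aV_a\,dy_a$, and $V_z/z$ is smooth because $V$ is tangent. Apply Lemma \ref{frame} to (J2) with $w=(V_z/z,(V_a),0)$, or $w=V_z/z$ if $d=1$, and to (J1) with $w=(V,0)$. Patching the solutions with the $\chi_Q$ gives functions $b_j$, bounded in $H^{s-1}$, with
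\[
\sum_jb_j\nabla e_j=V\quad\text{on }\cO.
\]
The function $b=\sum_jb_j\Delta e_j$ is also bounded in $H^{s-1}$, and the product rule gives
\begin{equation}\label{product}
\sum_j\nabla e_j\cdot\nabla(b_j\psi)=\nabla\cdot(\psi V)-b\psi.
\end{equation}
By (\ref{mult}), multiplication by $b_j$ or $b$ is bounded on $L^2$ and on $H^2_0$. So once $S_j$ is constructed we may take $S_j^V\psi=b_j\psi+S_j(b\psi)$.

Let $d\ge2$. The same construction with $w=(0,\dots,0,1)$ gives $a_j$, bounded in $H^{s-1}$, with $\sum_ja_j\nabla e_j=0$ and $\sum_ja_j\Delta e_j=1$. As in (\ref{product}), $S_j\psi=-a_j\psi$ satisfies (\ref{repeq}).

Let $d=1$, say $\cO=(0,1)$. The tangent field $\rho\partial_x$ gives $b_j^0$, bounded in $H^{s-1}$, with $\sum_jb_j^0e_j'=\rho$. Put $S_j\psi(x)=\int_{1/2}^xb_j^0\psi/\rho$, which satisfies (\ref{repeq}). By Hardy's inequality $\psi\mapsto\psi/\rho$ is bounded from $H_0^2$ to $H_0^1$, so $S_j:H_0^2\to H^2_\nu$ is bounded. The $L^2$-bound follows from the dual Hardy inequality $\|\int_x^{1/2}|\psi(r)|r^{-1}dr\|_{L^2(0,1/2)}\le2\|\psi\|_{L^2}$ and its analogue at the other end point.
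\end{proof}

\subsubsection{Proof of Theorem \ref{stab}}

Let $h=f-g$ and $\omega=\|P_{t,f}-P_{t,g}\|_{L^2\to L^2}$, so that $\|v_j\|_{L^2}\le\omega$. In view of Lemma \ref{forward}, (\ref{equiv}) and (\ref{sandwich}) will follow once we bound $\|h\|_{H^{-2}}$, $\|\rho h\|_{H^{-1}}$ and $\|h\|_*$ by a multiple of $\omega$.

\textbf{i) Negative norms.} Integrating (\ref{repeq}) against $h$ and using (\ref{basic}) gives, for each tangent $V$,
\begin{equation}\label{weak}
|\langle h,\psi\rangle|+|\langle h,\nabla\cdot(\psi V)\rangle|\lesssim\omega\|\psi\|_{H^2},\qquad\psi\in H_0^2.
\end{equation}
In particular $\|h\|_{H^{-2}}\lesssim\omega$. By Bogovskii's theorem \cite[Sec.~III.3]{Ga11}, every $\varphi\in H_0^1$ of mean zero is the divergence of some $\Phi\in(H_0^2)^d$ with $\|\Phi\|_{H^2}\lesssim\|\varphi\|_{H^1}$. Fix $\varphi_0\in C_c^\infty$ of integral one. A general $\varphi\in H^1_0$ can then be written as $\langle\varphi,1\rangle\varphi_0+\nabla\cdot\Phi$, and
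\[
\rho\varphi=\langle\varphi,1\rangle\rho\varphi_0-\Phi\cdot\nabla\rho+\sum_i\partial_{x_i}(\rho\Phi_i).
\]
The fields $\rho\partial_{x_i}$ are tangent, so (\ref{weak}) applies to each term. This proves
\begin{equation}\label{weighted}
\|\rho h\|_{H^{-1}}\lesssim\omega.
\end{equation}

\textbf{ii) The norm $\|h\|_*$.} Let $u\in H_\nu^{s+1}$ and $\psi\in H^2_\nu$ have norms $\lesssim1$. We must show $|B_h(u,\psi)|\lesssim\omega$. Replacing $\psi$ by $\chi_Q\psi$, we may assume that $\psi$ is supported in $\mathrm{supp}\,\chi_Q$. If $Q$ is interior, then $\nabla u\cdot\nabla\psi/\rho$ is bounded in $H_0^1$ and (\ref{weighted}) applies.

Let $Q$ be a boundary chart. Then $\partial_z\psi\in H_0^1$ by the Neumann condition, and $z^{-1}\partial_zu$ is bounded in $C^1$ by (\ref{jetbd}). So (\ref{weighted}) gives
\begin{equation}\label{normal}
|B_h^{\rm n}(u,\psi)|=|\langle\rho h,z^{-1}\partial_zu\,\partial_z\psi\rangle|\lesssim\omega.
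\end{equation}
This settles $d=1$. For $d\ge2$, integration by parts in $y$ gives
\[
B_h^{\rm tan}(u,\psi)=-\int_Q\psi\sum_{a,b}\partial_{y_b}\big(h\varpi G^{ab}\partial_{y_a}u\big)\,dz\,dy.
\]
The integrand is a pointwise linear function of $\psi Ju$, where $J$ is the jet (J3). By Lemma \ref{frame}, $Ju=\sum_ja_jJe_j$ with $a_j$ bounded in $H^{s-1}(Q)$ and $\partial_za_j=0$ at $z=0$. Hence the $a_j\psi$ are bounded in $H^2_\nu$, and
\[
B_h^{\rm tan}(u,\psi)=\sum_{j}B_h^{\rm tan}(e_j,a_j\psi)=\sum_j\big[B_h(e_j,a_j\psi)-B_h^{\rm n}(e_j,a_j\psi)\big].
\]
The first terms are $\lesssim\omega$ by (\ref{basic}). So are the second, by (\ref{normal}) applied to the pairs $(e_j,a_j\psi)$.

\textbf{iii) Compactly supported differences.} If $h=0$ outside $\cO_0$, take $\zeta\in C_c^\infty$ equal to one on $\cO_0$. Then $\langle h,\varphi\rangle=\langle\rho h,\zeta\varphi/\rho\rangle$ for $\varphi\in H^1$, so $\|h\|_{(H^1)^*}\lesssim\|\rho h\|_{H^{-1}}$. \qed

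\subsubsection{Boundary layers and proof of Corollary \ref{cor}}

Fix non-zero functions $\chi\in C_c^\infty((0,1))$ and $\chi_0\in C_c^\infty((0,1)^d)$.

\begin{lemma}\label{layer}
Let $m\in\mathbb N$ and $\varepsilon>0$ satisfy $(m+1)\varepsilon\le z_0$, and let $w\in C^\infty(\partial\cO)$. Then $h(z,y)=\varepsilon^{-1/2}\chi''(z/\varepsilon-m)w(y)$ satisfies
\[
\|h\|_*\lesssim\varepsilon^2\big(m\|w\|_{L^2(\partial\cO)}+\|\nabla w\|_{L^2(\partial\cO)}\big).
\]
\end{lemma}

\begin{proof}
Let $u,\psi$ be as in the definition of $\|h\|_*$. In this proof $dy$ is surface measure on $\partial\cO$, and $\varpi$ is the corresponding density in (\ref{coords}). Since $|\partial_zu|\lesssim z$ and $|\partial_z^2u|\lesssim1$, on the support of $h$ we have
\[
|\partial_z(\varpi\,\partial_zu\,\partial_z\psi)|\lesssim m\varepsilon\big(|\partial_z\psi|/z+|\partial_z^2\psi|\big).
\]
The last bracket is bounded in $L^2$ by Hardy's inequality. One integration by parts in $z$ thus gives $|B^{\rm n}_h(u,\psi)|\lesssim m\varepsilon^2\|w\|_{L^2}$.

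Next, $B_h^{\rm tan}(u,\psi)=\iint h\,W\psi\,dy\,dz$, where $W=\varpi\sum G^{ab}(\partial_{y_a}u)\partial_{y_b}$ is a $z$-dependent vector field on $\partial\cO$ with coefficients bounded in $H^s$. Integrating by parts once on the closed manifold $\partial\cO$, and then twice in $z$, we get
\[
B_h^{\rm tan}(u,\psi)=-\varepsilon^2\iint\varepsilon^{-1/2}\chi(z/\varepsilon-m)\,\partial_z^2\big[\psi\,Ww+\psi\,w\,\mathrm{div}_{\partial\cO}W\big]\,dy\,dz.
\]
By (\ref{mult}), $\psi W$ and $\psi\,\mathrm{div}_{\partial\cO}W$ are bounded in $H^2$. As $w$ does not depend on $z$, the Cauchy--Schwarz inequality bounds the integral by a multiple of $\|w\|_{H^1(\partial\cO)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bounds (\ref{holder}) follow from Theorem \ref{stab} and (\ref{interp}). For sharpness let $g=f_*\in(f_{\min},U)$ be constant and $f=g+\alpha h$, where $\alpha>0$ is small and fixed, and $h$ is one of
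\[
\varepsilon^{s-d/2}(\partial_1\chi_0)((x-x_0)/\varepsilon)\quad(x_0\in\cO),\qquad\varepsilon^{s-1/2}\chi''(z/\varepsilon-1).
\]
Both functions are bounded in $H^s$ and tend to zero uniformly as $\varepsilon\to0$, so $f\in\cF$. The first has $\|\rho h\|_{L^2}\simeq\varepsilon^s$ and $\|h\|_{(H^1)^*}\lesssim\varepsilon^{s+1}$. The second has $\|h\|_{L^2}\simeq\varepsilon^s$, and $\|h\|_*\lesssim\varepsilon^{s+2}$ by Lemma \ref{layer}. By Lemma \ref{forward}, no larger exponents are possible.

Finally, for $\psi\in H_0^2$, Proposition \ref{rep} with $k=0$ and the second bound in (\ref{basic}) give $|\langle f-g,\psi\rangle|\lesssim\max_{j\le\kappa}\|v_j\|_{H^2}\|\psi\|_{L^2}$. Together with (\ref{weyl}) this proves the last claim.
\end{proof}

\subsection{Information distances and concentration}

From now on $Y_i=X_{iD}$ and $p_f=p_{D,f}$, and
\[
\dd(f,g)=\|p_f-p_g\|_{L^2(\cO\times\cO)}=\|P_{D,f}-P_{D,g}\|_{HS}\simeq\|f-g\|_*.
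\]
Under $\PP_f$ each pair $(Y_{i-1},Y_i)$ has density $p_f$. The Kullback--Leibler divergence between the laws of $X^{(N)}$ is therefore $N\langle p_f,\log(p_f/p_g)\rangle$. By Lemma \ref{kernel} and comparison with the $\chi^2$-divergence,
\begin{equation}\label{KL}
\langle p_f,\log(p_f/p_g)\rangle+\|\log(p_f/p_g)\|_{L^2}^2\lesssim\dd(f,g)^2,\qquad f,g\in\cF.
\end{equation}

The embeddings $H^s\to L^2$ and $H^1\to L^2$ have entropy numbers of order $n^{-s/d}$ and $n^{-1/d}$ \cite[Sec.~3.3]{ET96}. An operator between Hilbert spaces has the same entropy numbers as its adjoint, and entropy numbers are submultiplicative. So $H^s\to(H^1)^*$ has entropy numbers $O(n^{-(s+1)/d})$. Since $\delta_N^{-d/(s+1)}=N\delta_N^2$, we conclude:
\begin{equation}\label{entropy}
\text{a bounded subset of $H^s$ has a $\delta_N$-net for }\|\cdot\|_{(H^1)^*}\text{ with at most }e^{CN\delta_N^2}\text{ points}.
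\end{equation}
By Lemma \ref{forward} the same holds for $\cF$ with the metric $\dd$.

For $w\in L^2(\cO\times\cO)$ put $Z_n(w)=n^{-1}\sum_{i=1}^nw(Y_{i-1},Y_i)-\langle w,p_f\rangle$. Bounds of the following kind are used in \cite{NS17,N24}. We include a proof for the present setting.

\begin{lemma}\label{bern}
For $f\in\cF$ we have $\EE_fZ_n(w)^2\lesssim\|w\|_{L^2}^2/n$. If $w$ is bounded, then for $x>0$
\[
\PP_f(|Z_n(w)|\ge x)\le C\exp\Big(-\frac{cnx^2}{\|w\|_{L^2}^2+x\|w\|_\infty}\Big).
\]
\end{lemma}

\begin{proof}
The function $\bar w(x)=\int w(x,x')p_f(x,x')dx'-\langle w,p_f\rangle$ has mean zero. The spectral gap and boundedness of $p_f$ give $\|P_{D,f}^k\bar w\|_\infty\lesssim e^{-ck}\|w\|_{L^2}$ for $k\ge1$. So $G=\sum_{k\ge0}P_{D,f}^k\bar w$ satisfies $\|G\|_{L^p}\lesssim\|w\|_{L^p}$ for $p=2,\infty$. The variables
\[
M_i=w(Y_{i-1},Y_i)-\langle w,p_f\rangle+G(Y_i)-G(Y_{i-1})
\]
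are martingale differences, and $nZ_n(w)=\sum_iM_i+G(Y_0)-G(Y_n)$. Given $(Y_l)_{l\le i-2}$, the pair $(Y_{i-1},Y_i)$ has a bounded density, so $\EE_f[M_i^2|Y_l,\,l\le i-2]\lesssim\|w\|_{L^2}^2$. The variance bound follows. For the tail bound, apply Bernstein's inequality for martingales \cite{F75} separately to the even and the odd indices, using $|M_i|\lesssim\|w\|_\infty$. The term $G(Y_0)-G(Y_n)$ matters only if $nx\lesssim\|w\|_\infty$, and then the claim is trivial for large $C$.
\end{proof}

\subsection{Minimax estimation: proof of Theorem \ref{minimax}}

\subsubsection{Upper bounds in A) and B)}

Take a $\delta_N$-net of $(\cF,\dd)$ with at most $e^{CN\delta_N^2}$ points. Let $\tilde f_N$ minimise $\|p_g\|_{L^2}^2-2N^{-1}\sum_ip_g(Y_{i-1},Y_i)$ over $g$ in this net. Up to a constant the criterion equals $\dd(g,f)^2-2Z_N(p_g)$. Let $g_*$ be a point of the net nearest to $f$. If $\tilde f_N=g$ and $x=\dd(g,f)\ge2\delta_N$, then $w=p_g-p_{g_*}$ satisfies $Z_N(w)\ge3x^2/8$, while $\|w\|_{L^2}\le3x/2$ and $\|w\|_\infty\lesssim1$. By Lemma \ref{bern} this has probability at most $Ce^{-cNx^2}$. A union bound gives $c_1,L_0>0$ such that
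\begin{equation}\label{pilot}
\sup_{f\in\cF}\PP_f\big(\dd(\tilde f_N,f)\ge L\delta_N\big)\le e^{-c_1L^2N\delta_N^2},\qquad L\ge L_0.
\end{equation}
Hence $\EE_f\dd(\tilde f_N,f)^2\lesssim\delta_N^2$. By Theorem \ref{stab}, $P_{t,\tilde f_N}$ attains the rate in A). By (\ref{holder}) and Jensen's inequality, $\tilde f_N$ attains the rate in B).

\subsubsection{The upper bound in C)}\label{onestep}

We estimate local Fourier coefficients of $f$ on dyadic layers along $\partial\cO$, by a one-step correction of the preceding estimator. The correction uses estimating functions built from eigenfunctions, in the spirit of \cite{KS99}. Put $\varepsilon=r_N^{1/s}$; we may assume $2\varepsilon<z_0$. Linear maps and the pairing $\langle\cdot,\cdot\rangle$ are extended (bi)linearly to complex functions.

\textbf{i) Local Fourier coefficients.} Fix $\gamma\in C_c^\infty((1/8,1))$ equal to one on $[1/4,1/2]$. To each boundary chart $Q$ and each $R=2^{-l}z_0\ge\varepsilon$, $l\ge0$, attach the box and cut-off
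\[
B=(0,R)\times(-\pi,\pi)^{d-1},\qquad\chi_B=\gamma(z/R)\chi_Q.
\]
On each interior chart $Q$ choose affine coordinates $(z,y)\in(0,z_0)\times(-\pi,\pi)^{d-1}$, with Jacobian $\varpi$, and set $B=Q$, $R=z_0$, $\chi_B=\chi_Q$. In all cases $z\simeq R$ on $\mathrm{supp}\,\chi_B$. These supports have bounded overlap, and $\sum_B\chi_B^2\gtrsim1$ at all points at distance at least $\varepsilon$ from $\partial\cO$. For $\iota=(B,m,k)$ with $(m,k)\in\mathbb Z\times\mathbb Z^{d-1}$ define
\[
E_\iota=R^{-1/2}e^{2\pi imz/R+ik\cdot y},\qquad\varphi_\iota=\chi_BE_\iota/\varpi\in C_c^\infty(\cO).
\]
Let $I$ be the set of $\iota$ with $|m|\le\Lambda R/\varepsilon$ and $|k|\le\Lambda/\varepsilon$, and put $[v]^2=\sum_{\iota\in I}|\langle v,\varphi_\iota\rangle|^2$. We claim that for a large constant $\Lambda$,
\begin{equation}\label{sampling}
[v]\lesssim\|v\|_{L^2}\lesssim[v]+\varepsilon^s\|v\|_{H^s},\qquad v\in H^s.
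\end{equation}
The first bound is Bessel's inequality. For the second, comparing $v(z,y)$ with $v(z+\varepsilon,y)$ in the layer $z<\varepsilon$ gives $\|v\|_{L^2}^2\lesssim\sum_B\|\chi_Bv\|_{L^2}^2+\varepsilon^2\|\nabla v\|_{L^2}^2$. In Parseval's identity for $\chi_Bv$, the frequencies outside $I$ contribute $\lesssim(\varepsilon/\Lambda)^2\|\nabla(\chi_Bv)\|_{L^2}^2$. Since $|\nabla\chi_B|\lesssim1/R\le1/\varepsilon$, we get
\[
\|v\|_{L^2}^2\le C\big([v]^2+\varepsilon^2\|\nabla v\|_{L^2}^2+\Lambda^{-2}\|v\|_{L^2}^2\big),
\]
with $C$ independent of $\varepsilon$ and $\Lambda\ge1$. Fix $\Lambda$ with $C\Lambda^{-2}\le1/4$. By interpolation and Young's inequality, $C\varepsilon^2\|\nabla v\|_{L^2}^2\le\|v\|_{L^2}^2/4+C'\varepsilon^{2s}\|v\|_{H^s}^2$. This proves (\ref{sampling}).

\textbf{ii) Decomposition of the $\varphi_\iota$.} For each chart fix tangent fields $V_0,V_1,\dots,V_{d-1}$ that agree near $\mathrm{supp}\,\chi_Q$ with $z\partial_z,\partial_{y_1},\dots,\partial_{y_{d-1}}$. They form a finite list that does not depend on $N$. The coordinate formula for the divergence gives
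\[
\nabla\cdot\Big(\frac Rz\varphi_\iota V_0\Big)=2\pi im\,\varphi_\iota+\frac{R\,\partial_z\chi_B}{\varpi}E_\iota,\qquad\nabla\cdot(\varphi_\iota V_a)=ik_a\varphi_\iota+\frac{\partial_{y_a}\chi_B}{\varpi}E_\iota.
\]
Solve for $\varphi_\iota$ in the identity belonging to the largest of $|m|,|k_1|,\dots,|k_{d-1}|$. This gives
\[
\varphi_\iota=\psi_\iota^0+\nabla\cdot(\psi^1_\iota V_\iota),
\]
with $V_\iota$ in the list; for $(m,k)=0$ we take $\psi_\iota^0=\varphi_\iota$ and $\psi^1_\iota=0$. Each $\psi_\iota^l$ has the form $c\,\vartheta E_\iota$ with $|c|\lesssim(1+|m|+|k|)^{-1}$. Here $\vartheta$ is one of $d+2$ functions depending only on $B$, which are supported in $\mathrm{supp}\,\chi_B$ and satisfy $|\partial_z^r\partial_y^\beta\vartheta|\lesssim R^{-r}$. Differentiation, Bessel's inequality and bounded overlap give, for $l=0,1$ and $F\in L^2$,
\begin{equation}\label{psi}
\|\psi_\iota^l\|_{H^2}^2\lesssim\sigma_\iota:=\frac{(1+|m|)^4R^{-4}+|k|^4}{1+m^2+|k|^2},\qquad\sum_{\iota\in I}|\langle F,\psi_\iota^l\rangle|^2\lesssim\|F\|_{L^2}^2.
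\end{equation}

We now sum $\sigma_\iota$ over one box. The terms $|k|^4$, absent for $d=1$, contribute at most $\sum_{m,k}|k|^2\lesssim R\varepsilon^{-d-2}$. For the others we use
\[
\sum_{|k|\le\Lambda/\varepsilon}\frac1{1+m^2+|k|^2}\lesssim\begin{cases}(1+|m|)^{-2},&d=1,\\(1+|m|)^{-1},&d=2,\\(1+|m|)^{-1/2}\varepsilon^{5/2-d},&d\ge3.\end{cases}
\]
The last case follows from $1+m^2+|k|^2\gtrsim(1+|m|)^{1/2}(1+|k|)^{3/2}$. Summing over $|m|\le\Lambda R/\varepsilon$, the box contributes at most a multiple of $R^{-1}\varepsilon^{-3}$, $\varepsilon^{-4}$ and $R^{1/2}\varepsilon^{-d-2}$ in the three cases. Summing over the dyadic $R\in[\varepsilon,z_0]$ gives $\varepsilon^{-4}$, $\varepsilon^{-4}\log(1/\varepsilon)$ and $\varepsilon^{-d-2}$. By (\ref{rN}) we therefore have, in every dimension,
\begin{equation}\label{var}
\frac1N\sum_{\iota\in I}\sigma_\iota\lesssim\varepsilon^{2s}=r_N^2.
\end{equation}

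\textbf{iii) The estimator.} Let $n=\lfloor(N-1)/2\rfloor$, and compute $g=\tilde f_n$ from $Y_0,\dots,Y_n$. Note that $g$ takes finitely many values. Let $(\lambda_j,e_j)$ be the eigenpairs of $A_g$. With the maps of Proposition \ref{rep}, put $\Psi_{\iota,j}=S_j\psi_\iota^0+S_j^{V_\iota}\psi_\iota^1\in H^2_\nu$. Then $\varphi_\iota=\sum_j\nabla e_j\cdot\nabla\Psi_{\iota,j}$ and $\|\Psi_{\iota,j}\|_{H^2}^2\lesssim\sigma_\iota$. We estimate $\langle f,\varphi_\iota\rangle$ by
\[
\hat T_\iota=\langle g,\varphi_\iota\rangle-\frac1n\sum_{i=n+2}^{2n+1}\sum_{j=1}^\kappa(A_g\Psi_{\iota,j})(Y_{i-1})\big[e^{D\lambda_j}e_j(Y_i)-e_j(Y_{i-1})\big].
\]
Let $\hat f_N$ minimise $\sum_{\iota\in I}|\hat T_\iota-\langle f',\varphi_\iota\rangle|^2$ over $f'$ in a finite $\varepsilon^s$-net of $(\cF,\|\cdot\|_{L^2})$. By (\ref{sampling}) and the triangle inequality,
\begin{equation}\label{reduce}
\|\hat f_N-f\|_{L^2}^2\lesssim\varepsilon^{2s}+\sum_{\iota\in I}|\hat T_\iota-\langle f,\varphi_\iota\rangle|^2.
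\end{equation}

\textbf{iv) Variance and bias.} The joint law of $(Y_0,\dots,Y_n)$ and $(Y_{n+1},\dots,Y_{2n+1})$ has density $p_f(Y_n,Y_{n+1})\lesssim1$ with respect to the product of its marginals. In bounding the expectation of (\ref{reduce}) we may thus treat the two blocks as independent, and condition on $g$. Lemma \ref{bern} then gives $\mathrm{Var}(\hat T_\iota)\lesssim\sigma_\iota/N$. By (\ref{var}) the variances sum to $O(r_N^2)$.

For the bias let $h=f-g$, $\omega=\dd(f,g)\lesssim1$ and $v_j=(P_{D,f}-P_{D,g})e_j$. Given $Y_{i-1}$, the square bracket in $\hat T_\iota$ has mean $e^{D\lambda_j}v_j(Y_{i-1})$. So $\hat T_\iota$ has mean $\langle g,\varphi_\iota\rangle-\sum_j\langle e^{D\lambda_j}A_gv_j,\Psi_{\iota,j}\rangle$. On the other hand $\langle h,\varphi_\iota\rangle=\sum_jB_h(e_j,\Psi_{\iota,j})$. By (\ref{inverted}) the bias of $\hat T_\iota$ is therefore
\[
\sum_j\langle F_j,\Psi_{\iota,j}\rangle,\qquad F_j=\Gamma_jv_j-e^{D\lambda_j}\nabla\cdot(h\nabla v_j).
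\]
The maps $S_j$ and $S_j^V$ extend boundedly to $L^2$. Moving them onto $F_j$ and using (\ref{psi}), we see that the squared biases sum to at most a multiple of $\sum_j\|F_j\|_{L^2}^2$.

Since $\|v_j\|_{L^2}\le\omega$ and $\|v_j\|_{H^{s+1}}\lesssim1$, interpolation gives $\|v_j\|_{H^k}\lesssim\omega^{1-k/(s+1)}$. By (\ref{holder}) and $s-2>d/2$,
\[
\|h\|_\infty\lesssim\|h\|_{H^{s-2}}\lesssim\|h\|_{L^2}^{2/s}\lesssim\omega^{2/(s+2)}\lesssim\omega^{1/(s+1)}.
\]
As $\|\nabla h\|_\infty\lesssim1$, it follows that
\[
\|F_j\|_{L^2}\lesssim\|v_j\|_{H^1}+\|h\|_\infty\|v_j\|_{H^2}\lesssim\omega^{s/(s+1)}.
\]
By (\ref{pilot}), $\EE_f\,\omega^{2s/(s+1)}\lesssim\eta_N^2\lesssim r_N^2$. Thus $\EE_f\|\hat f_N-f\|_{L^2}^2\lesssim r_N^2$, uniformly over $\cF$.

\subsubsection{Lower bounds}

We use Assouad's method \cite[Sec.~2.7]{T09} in the following form. Suppose that $f_\tau=f_*+\sum_i\tau_ih_i$ lies in $\cF$ for every binary vector $\tau$, and that
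\begin{equation}\label{assouad}
\|h_i\|_*\lesssim\alpha N^{-1/2},\qquad\ell(f_\tau,f_{\tau'})^2\gtrsim\sum_iw_i|\tau_i-\tau_i'|,
\end{equation}
where $\ell$ is the distance defining the loss. If $\alpha>0$ is a small constant, then by (\ref{KL}) and Pinsker's inequality the laws at neighbouring vertices are within $1/2$ in total variation. Given an estimator, let $\hat\tau$ be a vertex nearest to it. For uniformly random $\tau$, each event $\hat\tau_i\ne\tau_i$ has probability at least $1/4$. So for some $\tau$ the variable $\sum_iw_i|\hat\tau_i-\tau_i|$ has mean at least $\mathsf W/4$, where $\mathsf W=\sum_iw_i$. Being bounded by $\mathsf W$, it is at least $\mathsf W/8$ with probability at least $1/8$. On that event the squared loss is $\gtrsim\mathsf W$, by the triangle inequality. It remains to construct families with $\mathsf W\gtrsim\varrho_N^2$.

\textbf{i) Interior perturbations.} Let $\varepsilon=N^{-1/(2s+2+d)}$. Choose $\simeq\varepsilon^{-d}$ disjoint cubes $x_i+\varepsilon(0,1)^d\subset\cO_0$, and put $h_i=\alpha\varepsilon^s(\partial_1\chi_0)((x-x_i)/\varepsilon)$. Then $\|f_\tau-f_*\|_{H^s}\lesssim\alpha$, so $f_\tau\in\cF$ for small $\alpha$. Integration by parts gives $\|h_i\|_{(H^1)^*}\lesssim\alpha\varepsilon^{s+1+d/2}=\alpha N^{-1/2}$. For the $L^2$-losses (\ref{assouad}) holds with $w_i=\alpha^2\varepsilon^{2s+d}$, and $\mathsf W\simeq\alpha^2\eta_N^2$. This proves B), and C) for $d\ge3$.

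For $h=f_\tau-f_{\tau'}$ we have $\|h\|_{L^2}^2\le\|h\|_{(H^1)^*}\|h\|_{H^1}\lesssim\varepsilon^{-1}\|h\|_{(H^1)^*}\|h\|_{L^2}$. By Theorem \ref{stab}, (\ref{assouad}) then holds for the losses in A) with $w_i=\alpha^2\varepsilon^{2s+2+d}$, and $\mathsf W\simeq\alpha^2\delta_N^2$.

\textbf{ii) The boundary for $d=1$.} Let $\varepsilon=N^{-1/(2s+4)}$, and use the single function $h_1=\alpha\varepsilon^{s-1/2}\chi''(z/\varepsilon-1)$. Its $H^s$-norm is $O(\alpha)$, and $\|h_1\|_*\lesssim\alpha\varepsilon^{s+2}=\alpha N^{-1/2}$ by Lemma \ref{layer}. Here $\mathsf W=\|h_1\|_{L^2}^2\simeq\alpha^2r_N^2$.

\textbf{iii) The boundary for $d=2$.} Let $\varepsilon=(\log N/N)^{1/(2s+4)}$. Let $y$ be arc length on one component of $\partial\cO$, of length $l_0$. In the collar of that component define, for $1\le k\le m\le z_0/\varepsilon-1$,
\[
h_{m,k}=a_m\,\varepsilon^{-1/2}\chi''(z/\varepsilon-m)\cos(2\pi ky/l_0),\qquad a_m=\frac{\alpha}{\sqrt N\,\varepsilon^2m}.
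\]
Lemma \ref{layer} gives $\|h_{m,k}\|_*\lesssim a_m\varepsilon^2m=\alpha N^{-1/2}$. The $h_{m,k}$ are orthogonal for the measure $dz\,dy$, which is comparable to $dx$. Hence (\ref{assouad}) holds with $w_{m,k}=a_m^2$, and
\[
\mathsf W=\sum_mma_m^2\simeq\frac{\alpha^2\log(1/\varepsilon)}{N\varepsilon^4}\simeq\alpha^2\varepsilon^{2s}=\alpha^2r_N^2.
\]
For fixed $r,r'$ with $r+r'\le s$, the derivatives $\partial_z^r\partial_y^{r'}h_{m,k}$ are again orthogonal. Their norms are $\lesssim\varepsilon^{-s}a_m$, because $k\lesssim1/\varepsilon$. Thus $\|f_\tau-f_*\|_{H^s}^2\lesssim\varepsilon^{-2s}\mathsf W\lesssim\alpha^2$, and $f_\tau\in\cF$ for small $\alpha$. This completes the proof of Theorem \ref{minimax}, and hence of Theorem \ref{intro2}. \qed

\subsection{Bayesian contraction: proof of Theorem \ref{bayes}}

We follow the scheme of \cite{NS17,N24}, with plug-in tests as in \cite{GN11} and the treatment of posterior means from \cite{MNP21}. Using (\ref{pilot}) for the tests removes the restriction $s>2d-1$. Put $n_N=N\delta_N^2$, regard $\Pi$ as the law of the vector $c$ in (\ref{prior}), and write $\theta=\theta_c$. Constants may now depend on $C_0$ and $\theta_0$. We shall use that
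\begin{equation}\label{link}
f_\theta-f_0=\mu_\theta\,(\theta-\theta_0),\qquad\mu_\theta=f_{\min}\int_0^1e^{\theta_0+r(\theta-\theta_0)}dr,
\end{equation}
where $\mu_\theta$ and $1/\mu_\theta$ are bounded in $C^1$ when $\theta$ is bounded in $H^s$. Also $E^\Pi e^{n_N|c|^2/4}=2^{K/2}$ and $K\le C_0n_N$, so there is $R_0$ with
\begin{equation}\label{tail}
\Pi(|c|>R)\le e^{-R^2n_N/8}\le1/2,\qquad R\ge R_0.
\end{equation}

\textbf{i) Small balls and the denominator.} We bound the small ball probability through entropy, as in \cite{KL93}. The set $\mathcal C=\{c:|c|\le2R_0,\ \|\theta_c\|_{(H^1)^*}\le\delta_N\}$ is convex and symmetric. By (\ref{entropy}), the ball $\{|c|\le R_0\}$ is covered by $e^{Cn_N}$ of its translates. By Anderson's inequality no translate has more prior mass than $\mathcal C$, so $\Pi(\mathcal C)\ge e^{-Cn_N}/2$. For $\mathcal B=c^0+\mathcal C$, the Gaussian shift inequality \cite[Cor.~2.6.18]{GN16} gives
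\[
\Pi(\mathcal B)\ge e^{-n_N|c^0|^2/2}\,\Pi(\mathcal C)\ge e^{-C'n_N}.
\]
On $\mathcal B$ the function $\theta$ is bounded in $H^s$ and $\|\theta-\theta_0\|_{(H^1)^*}\lesssim\delta_N$. Hence $\dd(f_\theta,f_0)\lesssim\delta_N$, by (\ref{link}) and Lemma \ref{forward}.

Let $w$ be the average of $\log(p_{f_\theta}/p_{f_0})$ under $\Pi(\cdot|\mathcal B)$. By (\ref{KL}), $\langle w,p_{f_0}\rangle\ge-C\delta_N^2$ and $\|w\|_{L^2}\lesssim\delta_N$. Lemma \ref{bern} gives $\PP_{f_0}(Z_N(w)<-\delta_N^2)\lesssim1/n_N\to0$. By Jensen's inequality there is thus a constant $A$ such that the events
\[
\Omega_N=\Big\{\int\prod_{i=1}^N\frac{p_{f_\theta}}{p_{f_0}}(Y_{i-1},Y_i)\,d\Pi\ge e^{-An_N}\Big\}
\]
satisfy $\PP_{f_0}(\Omega_N)\to1$.

\textbf{ii) Tests.} Fix $R\ge R_0$ with $R^2/8\ge2A+2$. Choose $U$ so that $\cF(U)$ contains $f_0$ and all $f_{\theta_c}$ with $|c|\le R$. Let $\tilde f_N$ be the estimator in (\ref{pilot}) for this class, and fix $L\ge L_0$ with $c_1L^2\ge2A+2$. Define
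\[
\Omega_N'=\{\dd(\tilde f_N,f_0)<L\delta_N\},\qquad\mathcal G=\{c:|c|\le R,\ \dd(f_\theta,f_0)\le2L\delta_N\}.
\]
By (\ref{pilot}) and (\ref{tail}), $\PP_{f_0}(\Omega'_N)\to1$ and $\int_{\mathcal G^c}\PP_{f_\theta}(\Omega_N')\,d\Pi\le2e^{-(2A+2)n_N}$.

Let $H=1+\|\theta\|_{H^s}+\|f_\theta\|_{H^s}$. Since $H^s$ is an algebra, $H\lesssim e^{C|c|}$, and so $E^\Pi H^2\lesssim1$ by (\ref{tail}). Fubini's theorem and the Cauchy--Schwarz inequality give
\[
\EE_{f_0}\Big[1_{\Omega_N\cap\Omega_N'}E^\Pi\big[H1_{\mathcal G^c}|X^{(N)}\big]\Big]\le e^{An_N}\int_{\mathcal G^c}H\,\PP_{f_\theta}(\Omega_N')\,d\Pi\lesssim e^{-n_N}.
\]
Therefore
\begin{equation}\label{ui}
E^\Pi\big[H1_{\mathcal G^c}|X^{(N)}\big]=O_{\PP_{f_0}}(e^{-n_N})=o_{\PP_{f_0}}(\delta_N).
\end{equation}

\textbf{iii) Conclusion.} On $\mathcal G$ we have $f_\theta\in\cF(U)$, and $\|f_\theta-f_0\|_*\lesssim\delta_N$ by Theorem \ref{stab}. So (\ref{ui}) gives $\Pi(\mathcal A_N|X^{(N)})\to1$ for large $M$. Clearly $\bar f_N\ge f_{\min}$. Jensen's inequality for $\|\cdot\|_{H^s}$ and $\|\cdot\|_*$, together with (\ref{ui}), gives $\PP_{f_0}(\bar f_N\in\mathcal A_N)\to1$. The bounds (\ref{rates}) follow from Theorem \ref{stab} and Corollary \ref{cor}, applied to $\cF(M)$.

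Under the support hypothesis, all $f_\theta-f_0$ vanish outside a fixed compact set, on which $\rho\gtrsim1$. The second bound in (\ref{rates}) is then a bound in $L^2(\cO)$. Moreover, Theorem \ref{stab} and (\ref{link}) give $\|\theta-\theta_0\|_{(H^1)^*}\lesssim\delta_N$ on $\mathcal G$. By (\ref{ui}), with probability tending to one, $\|\bar\theta_N\|_{H^s}\lesssim1$ and $\|\bar\theta_N-\theta_0\|_{(H^1)^*}\lesssim\delta_N$. Then $f_{\bar\theta_N}\in\mathcal A_N$ for large $M$, by (\ref{link}) and Lemma \ref{forward}. \qed

\subsection{Proofs of auxiliary results}\label{aux}

\subsubsection{Proof of Lemma \ref{dense}}

The eigenfunction series of $u$ need not converge in high order Sobolev norms, since the eigenfunctions satisfy further boundary conditions that depend on $g$. We use (\ref{ell}) instead.

Every $v\in C^1(\bar\cO)$ is a limit in $C^{0,1/2}$ of smooth Neumann functions. Indeed we may assume $v$ smooth. Let $\gamma_0\in C_c^\infty(\R)$ equal one near zero, and subtract $z\gamma_0(z/r)\partial_zv(0,y)$ from $v$. The result is a Neumann function. As $r\to0$ the correction is $O(r)$ in $L^\infty$ and $O(1)$ in $C^1$, hence $O(r^{1/2})$ in $C^{0,1/2}$.

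The functions $v=(1+A_g)u$, $g\in\cF$, are bounded in $C^1$, and so form a precompact subset of $C^{0,1/2}$. There is therefore a finite set of smooth Neumann functions which contains, for each $g$, some $w$ with $\|v-w\|_{C^{0,1/2}}\le\epsilon$. Then $\phi=(1+A_g)w$ satisfies $\|\phi\|_{C^1}\le C_\epsilon$, uniformly in $g$. We have
\[
\|P_{t,g}\phi\|_\infty\le\|\phi\|_\infty,\qquad\|P_{t,g}\phi-\phi\|_{L^2}\le\sqrt t\,\|A_g^{1/2}\phi\|_{L^2}\lesssim C_\epsilon\sqrt t.
\]
So $\|P_{t,g}\phi-\phi\|_{L^{2d}}\le\epsilon$ for some $t>0$ independent of $g$. By (\ref{weyl}), the eigenfunction series of $P_{t,g}\phi$ converges in $L^\infty$, uniformly in $g$. A partial sum $\tilde\phi$, of length $\kappa$ independent of $g$, thus satisfies $\|\phi-\tilde\phi\|_{L^{2d}}\le2\epsilon$. Put $\tilde u=(1+A_g)^{-2}\tilde\phi$. By (\ref{ell}) and $W^{2,2d}\subset C^{0,1/2}$,
\[
\|u-\tilde u\|_{C^2}\lesssim\|v-w\|_{C^{0,1/2}}+\|(1+A_g)^{-1}(\phi-\tilde\phi)\|_{W^{2,2d}}\lesssim\epsilon.
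\]
The constants here do not depend on $\epsilon$, and the lemma follows. \qed

\subsubsection{Proof of Lemma \ref{kernel}}

The upper bound was noted after (\ref{weyl}). For $x\in\bar\cO$, the function $(t,x')\mapsto p_{t,f}(x,x')$ is a non-negative classical solution of the Neumann heat equation on $(0,\infty)\times\bar\cO$, with integral one. By the strong maximum principle and Hopf's lemma it is strictly positive. The map $f\mapsto p_{D,f}$ is continuous from $(\cF,\|\cdot\|_{L^2})$ to $L^2(\cO\times\cO)$ by Lemma \ref{forward}. Its range is bounded in $C^1$, so it is also continuous into $C(\bar\cO\times\bar\cO)$. Since $\cF$ is compact in $L^2$, the continuous positive function $(f,x,x')\mapsto p_{D,f}(x,x')$ has a positive minimum. \qed

\subsubsection{Proof of Proposition \ref{examples}}

A) For integer $k\ge1$, the domain of $(1+A_1)^{k/2}$ is a closed subspace of $H^k$ with equivalent norm. It contains the compactly supported elements of $H^k$, and equals $H^1$ for $k=1$. This gives part i) of Condition \ref{cond}. Let $\theta_{0,K}$ be the projection of $\theta_0$ onto $e_{0,1},\dots,e_{K-1,1}$. Then $\zeta\theta_{0,K}=\theta_{c^0}$ with $|c^0|\lesssim\|\theta_0\|_{H^s}$, and
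\[
\|\theta_0-\theta_{c^0}\|_{(H^1)^*}=\|\zeta(\theta_0-\theta_{0,K})\|_{(H^1)^*}\lesssim\lambda_{K,1}^{-(s+1)/2}\|\theta_0\|_{H^s}\lesssim\delta_N.
\]

B) Part i) is immediate. Put $\varepsilon=N^{-1/(2s+2+d)}$, and let $k\in\{1,s\}$ and $\psi\in H^k$. Extending $\psi$ to a compactly supported $H^k$-function on the cube and truncating its Fourier series gives a vector $c$ with
\begin{equation}\label{jackson}
\|\psi-\theta_c\|_{L^2}+\varepsilon^s|c|\lesssim\varepsilon^k\|\psi\|_{H^k}.
\end{equation}
Let $c^0$ minimise $\|\theta_0-\theta_c\|_{L^2}^2+\varepsilon^{2s}|c|^2$, and put $v=\theta_0-\theta_{c^0}$. By (\ref{jackson}) with $k=s$, we have $|c^0|\lesssim1$ and $\|v\|_{L^2}\lesssim\varepsilon^s$. The normal equations read $\langle v,\theta_c\rangle=\varepsilon^{2s}c^0\cdot c$ for all $c$. We conclude by the Aubin--Nitsche duality argument. For $\psi\in H^1$, and $c$ from (\ref{jackson}) with $k=1$,
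\[
|\langle v,\psi\rangle|\le\|v\|_{L^2}\|\psi-\theta_c\|_{L^2}+\varepsilon^{2s}|c^0||c|\lesssim\varepsilon^{s+1}\|\psi\|_{H^1}.
\]
Since $\varepsilon^{s+1}=\delta_N$, this is part ii). \qed

\end{document}
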